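\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setenumerate[1]{label={\textnormal{(\arabic*)}},itemsep=0.2em,topsep=0.2em}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sn}{\mathsf n}
\newcommand{\bA}{\mathbf A}
\newcommand{\bv}{\mathbf v}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
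\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\erfc}{erfc}
\renewcommand{\Re}{\operatorname{Re}}

\title{\textbf{Spectral radius and edge statistics of polynomials\\ in Ginibre matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of a noncommutative polynomial $P$ in independent complex Ginibre matrices near the boundary of the support of the limiting Brown measure. We prove that the spectral radius and the largest real part of an eigenvalue have Gumbel fluctuations, with a centering computed from $P$, whenever $P-z$ is irreducible at the extremal points $z$ of the limiting spectrum. This includes every homogeneous polynomial that is not a power. For every noncomposite $P$, we prove that the local statistics at all but finitely many boundary points are those of the Ginibre edge, and that the outlying eigenvalues are asymptotically Poisson. The proofs combine a Kac--Rice formula for Schur frames with a positive expansion for second moments of determinants.
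\end{abstract}

\tableofcontents

\section{Introduction}

The Brown measure \cite{Bro86} predicts where the eigenvalues of a large non-normal random matrix lie. For $R$-diagonal operators it was computed in \cite{HL00}. Kitagawa, Popa and Zhong \cite[Theorem 4.1, Corollary 5.3]{KPZ26} showed that homogeneous polynomials in free circular elements are $R$-diagonal and freely infinitely divisible, and that their Brown measures are supported on the whole spectrum, which is a disc. The boundary of this disc should therefore govern the extreme eigenvalues of the matrix model. One can ask the same question for a general polynomial, where rotation invariance is lost.

The macroscopic picture has recently been completed. Convergence of the eigenvalue distribution to the Brown measure was proved for quadratic polynomials in Ginibre matrices in \cite{CGH22}, and in every degree in \cite{Han26a}; see \cite{Han26b} for other entry laws. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ26} treated all polynomials in GUE matrices. They also proved that the Brown measure is supported on the whole spectrum and that the spectral radius converges. For self-adjoint noncomposite polynomials, bulk universality was obtained in \cite{GHW26}.

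Much less is known about fluctuations at the boundary. For one Ginibre matrix, the spectral radius \cite{Rid03} and the largest real part \cite{Ben10,CESX22} obey Gumbel laws, and the edge process is determinantal \cite{FH99,BS09}. These results extend to independent entries \cite{CES21,CEX23}, and the edge process also appears for additive deformations \cite{CCEJ24}. Products of Ginibre matrices can be treated through their explicit eigenvalue density \cite{AB12,JQ17}. A general polynomial has neither independent entries nor a known eigenvalue density.

This paper determines the boundary fluctuations for polynomials of arbitrary degree. Let $G_1,\dots,G_d$ be independent $N\times N$ matrices with independent standard complex Gaussian entries scaled to have variance $1/N$, and let $c_1,\dots,c_d$ be free standard circular elements. For a nonconstant $P\in\CC\langle x_1,\dots,x_d\rangle$, let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $P(G)$, and let $\Sigma$ be the spectrum of $P(c)$. A polynomial is \emph{irreducible} if it is not a product of two nonconstant polynomials. It is \emph{composite} if it equals $p(Q)$ for a univariate $p$ of degree at least two.

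Our main result is the following; the constants are identified in Theorem~\ref{thm:gumbel}.

\begin{theorem}\label{thm:A}
Let $h(z)=|z|$ or $h(z)=\Re z$, and put $h_*=\max_\Sigma h$. Assume that $P-z$ is irreducible for every $z\in\Sigma$ with $h(z)=h_*$. Then there are constants $\theta_*>0$, $\alpha\in[\frac14,\frac12]$, $\nu\in[1,\frac32]$ and $C_*\in\RR$ such that, with $\gamma_N=\alpha\log N-\nu\log\log N+C_*$,
\[
\lim_{N\to\infty}\PP\Big(\max_jh(\lambda_j)\le h_*+\sqrt{\frac{\gamma_N+x}{2\pi\theta_*N}}\Big)=e^{-e^{-x}},\qquad x\in\RR.
\]
\end{theorem}

The hypothesis is generic in a strong sense. For every noncomposite $P$, it holds for $h=|z|$ and $P+a$ for all $a\in\CC$ outside finitely many half-lines. It holds for $h=\Re z$ and $e^{\iu\phi}P$ for all but finitely many angles $\phi$. For the homogeneous polynomials of \cite{KPZ26}, the answer depends on only two moments; see Section~\ref{sec:examples}.

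\begin{theorem}\label{thm:B}
Let $P$ be homogeneous and not a proper power, with $\tau(|P(c)|^2)=1$, and put $\sigma^2=\tau(|P(c)|^4)-1$. Then, for $x\in\RR$,
\[
\lim_{N\to\infty}\PP\Big(\max_j|\lambda_j|\le1+\sigma\sqrt{\frac{\log(N/(2\pi\sigma^2))-2\log\log N+2x}{4N}}\Big)=e^{-e^{-x}}.
\]
\end{theorem}

Both statements come from an asymptotic formula for all correlation functions near the boundary. That formula also gives the local limits, stated precisely in Theorems~\ref{thm:edge} and~\ref{thm:poisson}.

\begin{theorem}\label{thm:C}
Let $P$ be noncomposite. At all but finitely many points of $\partial\Sigma$, the eigenvalue process on the scale $N^{-1/2}$ converges to the Ginibre edge process. Along any compact part of $\partial\Sigma$ that avoids the exceptional points, the eigenvalues lying outside $\Sigma$ at distance much larger than $N^{-1/2}$ are asymptotically Poisson, with an explicit intensity.
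\end{theorem}

The eigenvalues of $p(Q(G))$ are the images of those of $Q(G)$, so Theorem~\ref{thm:C} also describes composite polynomials branch by branch. We do not treat adjoints, non-Gaussian entries, or the exceptional boundary points.

The proof has three inputs. The first is the factorization theory of \cite{KV17,HKV18,Vol20}. Irreducible linearizations were used for random polynomials in \cite{Han26a,CKMYZ26}, and the noncomposite condition appears in \cite{GHW26}. The second is a Kac--Rice formula. It combines the partial Schur decomposition of \cite{EKS94,MO23} with the eigenpair formula of \cite{Fyo25}; the new point is to apply it to a matrix pencil, where the Gram matrix of the frame becomes an integration variable. The third is an exact formula for second moments of determinants. Its integral form extends dualities known for one Ginibre matrix \cite{Gre16,LZ22}, and its limit outside the spectrum has the form of the free Szeg\H{o} theorem for Haar unitaries \cite{JRR26}. We use a version with nonnegative terms, which stays accurate at any distance much larger than $N^{-1/2}$ from the boundary. No local law or least singular value estimate is needed.

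\subsection*{Organization of the paper}
Section~\ref{sec:prelim} constructs the pencil and describes $\partial\Sigma$. Section~\ref{sec:moments} computes second moments of determinants, and Section~\ref{sec:corr} reduces the correlation functions to them. Section~\ref{sec:edge} proves edge universality. Section~\ref{sec:extreme} proves the Poisson and Gumbel laws and gives examples.

\section{Preliminaries}\label{sec:prelim}

Adding a constant to $P$ only translates the picture, so we assume $P(0)=0$, except in Section~\ref{sec:gumbel}. We write $M_m=M_m(\CC)$, $\Tr$ for the unnormalized trace, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $\partial$ for the Wirtinger derivative. Constants $c,C>0$ do not depend on $N$.

\subsection{Linearization and irreducibility}

Let $\Omega^{(n)}$ be a $d$-tuple of $n\times n$ matrices whose entries are independent commuting variables. We use the following facts.

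\begin{theorem}\label{thm:algebra}
Let $f\in\CC\langle x_1,\dots,x_d\rangle$ be nonconstant.
\begin{enumerate}
\item \textnormal{\cite[Corollary 3.4]{KV17}} If $B_1,\dots,B_d\in M_m$ are not jointly nilpotent, then $\det(1-\sum B_i\otimes\Omega_i^{(n)})$ is nonconstant for large $n$.
\item \textnormal{\cite[Section 2]{Vol20}} The polynomial $\det f(\Omega^{(n)})$ is nonconstant for large $n$.
\item \textnormal{\cite[Theorem C, Lemma 4.2]{HKV18}} If $f$ is irreducible and $f(0)\ne0$, then $\det f(\Omega^{(n)})$ is irreducible for large $n$.
\item \textnormal{\cite[Theorem A, Section 3]{Vol20}} If $f$ is noncomposite, then $f-z$ is irreducible for all but finitely many $z$. If $f$ is homogeneous and not a proper power, then $f-z$ is irreducible for all $z\neq0$.
\end{enumerate}
\end{theorem}

Define shifts $\mathsf s_i$ by $g=g(0)+\sum_ix_i\,\mathsf s_ig$. The span of all $\mathsf s_{i_l}\cdots\mathsf s_{i_1}P$ with $l\ge1$ contains $1$. Choose a basis $g_1=1,g_2,\dots,g_m$ of it, adapted to the filtration by degree, with $g_a(0)=0$ for $a\ge2$. Define $A_1,\dots,A_d\in M_m$ by
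\begin{equation}\label{eq:lin}
\sum_iA_ix_i\,(g_1,g_2,\dots,g_m)^{\mathsf T}=(P,g_2,\dots,g_m)^{\mathsf T}.
\end{equation}
The rows of the $A_i$ span $\CC^m$, so the $A_i$ have no common kernel. Their ranges span $\CC^m$, because $P,g_2,\dots,g_m$ are linearly independent. Let $J$ be the projection onto the first coordinate, and put
\[
A(z)=1-J+zJ,\qquad L_z=A(z)-\sum_iA_ix_i,\qquad A_i(z)=A(z)^{-1}A_i\quad(z\ne0).
\]
Deleting the first row and column of $L_z$ leaves a unipotent triangular matrix. By \eqref{eq:lin}, the Schur complement is $z-P$. Hence $\det L_z(X)=\det(z-P(X))$ for all matrix tuples $X$.

\begin{lemma}\label{lem:irr}
If $z\ne0$ and $P-z$ is irreducible, then the $A_i(z)$ generate $M_m$.
\end{lemma}

\begin{proof}
Put the $A_i(z)$ in block triangular form, with diagonal blocks that are irreducible or zero. The first and last blocks are nonzero, since there is no common kernel and the ranges span. If there were at least two blocks, Theorem~\ref{thm:algebra}(1) would make $\det(z-P(\Omega^{(n)}))$ reducible for large $n$. This contradicts Theorem~\ref{thm:algebra}(3). Burnside's theorem finishes the proof.
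\end{proof}

\subsection{The spectrum and its boundary}

For $z,w\ne0$, define a map on $M_m$ and its determinant by
\[
\eta_{z,w}(X)=\sum_iA_i(z)XA_i(w)^*,\qquad \sD(z,w)=\det(1-\eta_{z,w}).
\]
The function $\sD$ is holomorphic in $z$, and $\sD(w,z)=\overline{\sD(z,w)}$. Let $r(z)$ be the spectral radius of the completely positive map $\eta_z=\eta_{z,z}$. It is an eigenvalue of $\eta_z$, and it is continuous and semialgebraic in $z$. Descriptions of $\Sigma$ related to the next lemma appear in \cite{Miy26,CKMYZ26}.

\begin{lemma}\label{lem:spec}
The function $\log r$ is subharmonic on $\CC\setminus\{0\}$, it tends to $\infty$ at $0$, and $\Sigma=\{0\}\cup\{r\ge1\}$.
\end{lemma}

\begin{proof}
The function $\log r$ is the decreasing limit, along $l=2^j$, of the subharmonic functions $l^{-1}\log\sum\|A_{i_1}(z)\cdots A_{i_l}(z)\|_2^2$. Next,
\[
m^2r(z)^l\ge\Tr(\eta_z^l)=\sum|\Tr A_{i_1}(z)\cdots A_{i_l}(z)|^2.
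\]
The traces on the right are polynomials in $1/z$. If all were constant, then $\det(1-P(X)/z)$ would be independent of $z$, hence equal to $1$, contradicting Theorem~\ref{thm:algebra}(2). So $r\to\infty$ at $0$.

For $z\ne0$, the operator $z-P(c)$ is invertible if and only if $L=1-\sum A_i(z)\otimes c_i$ is. Realize $c_i=l_i+l_i'^*$ with isometries having mutually orthogonal ranges. Put $S=\sum A_i(z)\otimes l_i$ and $S'=\sum A_i(z)\otimes l_i'^*$. Then $S'S=0$, $\|S^j\|^2=\|\eta_z^{*j}(1)\|$ and $\|S'^j\|^2=\|\eta_z^j(1)\|$. Thus $(S+S')^l=\sum_jS^jS'^{\,l-j}$ decays exponentially if $r(z)<1$, and $L$ is invertible.

Conversely, suppose $L$ is invertible. Let $U$, $V$, $B$ be the images under $\mathrm{id}\otimes\tau$ of $\epsilon(LL^*+\epsilon^2)^{-1}$, $\epsilon(L^*L+\epsilon^2)^{-1}$ and $(L^*L+\epsilon^2)^{-1}L^*$. The Dyson equation for the Hermitization of $L$ gives
\[
(\epsilon+\eta_z(V))U+B=1,\qquad(\epsilon+\eta_z(V))B^*=V.
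\]
As $\epsilon\to0$, we have $U\to0$, and $V/\epsilon$ tends to some $V_0\ge0$. Hence $B\to1$ and $V_0=1+\eta_z(V_0)$. It follows that $\sum_j\eta_z^j(1)\le V_0$, so $r(z)<1$.
\end{proof}

Suppose that the $A_i(z)$ generate $M_m$, which is an open condition on $z$. By the Perron--Frobenius theorem \cite{EHK78}, $r(z)$ is then an algebraically simple eigenvalue, and $\eta_z$ and $\eta_z^*$ have positive definite eigenvectors $\rho_z$ and $\ell_z$ for it. We normalize them by $\Tr\rho_z=\Tr(\ell_z\rho_z)=1$. All these objects are real analytic in $z$.

\begin{definition}
A point $w\in\partial\Sigma$ is \emph{regular} if the $A_i(w)$ generate $M_m$ and $\partial r(w)\ne0$. At such a point, let $\kappa(w)>0$ be the product of the nonzero eigenvalues of $1-\eta_w$, and put
\begin{equation}\label{eq:theta}
\beta(w)=\Tr(\ell_w\rho_w\ell_w\rho_w),\qquad\theta(w)=\frac{|\partial r(w)|^2}{\pi\beta(w)},\qquad\sn(w)=-\frac{\overline{\partial r(w)}}{|\partial r(w)|}.
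\end{equation}
\end{definition}

Near a regular point, $\partial\Sigma$ is an analytic curve of regular points, with outer normal $\sn$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item Let $w\in\partial\Sigma$ lie on the boundary of an open disc disjoint from $\Sigma$. If $P-w$ is irreducible, then $w$ is regular.
\item If $P$ is noncomposite, all but finitely many points of $\partial\Sigma$ are regular.
\item A point $w\in\Sigma$ maximizes $\Re(e^{\iu\phi}z)$ on $\Sigma$ for at most one angle $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Lemma~\ref{lem:irr} and Hopf's lemma, since $\log r<0$ in the disc and $\log r(w)=0$. The set $\CC\setminus\Sigma$ is open and semialgebraic, so all but finitely many of its boundary points admit such a disc.  With Theorem~\ref{thm:algebra}(4), this gives (2).

For (3), note that $\Sigma$ has interior points, so two different angles would give a sector of opening larger than $\pi$, with vertex $w$, in which $r<1$. Comparison with a harmonic function in a slightly smaller sector gives $\log r(z)\le-c|z-w|^s$ on the bisector, for some $s<1$. On the other hand, the mean of the eigenvalues of $\eta_z$ that tend to $1$ as $z\to w$ is smooth in $z$. Hence $r(z)\ge1-C|z-w|$, a contradiction.
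\end{proof}

Part (3) and Theorem~\ref{thm:algebra}(4) give the genericity claims made after Theorem~\ref{thm:A}. Indeed, if $w+a$ has maximal modulus in $\Sigma+a$, then $w$ maximizes the linear functional in the direction $w+a$.

\subsection{Interaction between boundary points}

Let $w$ be regular. Since $\eta_w(\rho_w)=\rho_w$, we have $(1-\eta_{z,w})\rho_w=(z-w)z^{-1}J\rho_w$. Define $\Lambda_{z,w}\colon M_m\to M_m$ by
\[
\Lambda_{z,w}(X+t\rho_w)=(1-\eta_{z,w})X+tz^{-1}J\rho_w\qquad(\Tr X=0,\ t\in\CC),
\]
and put $\sE(z,w)=\det\Lambda_{z,w}$. Then $\sE$ is continuous, and
\begin{equation}\label{eq:DE}
\sD(z,w)=(z-w)\sE(z,w),\qquad\sE(w,w)=-\kappa(w)\,\partial r(w).
\end{equation}

\begin{lemma}\label{lem:E}
Let $z$ and $w$ be regular, possibly equal. Then $\sE(z,w)\ne0$. Moreover, if $e,e'\in M_m$ satisfy $e'L_w-L_ze\in\CC J$, then $e=e'$ is a scalar.
\end{lemma}

\begin{proof}
The case $z=w$ of the first claim is \eqref{eq:DE}. Let $z\ne w$, and suppose $\eta_{z,w}(X)=X\ne0$. Conjugate the two tuples so that $\eta_z(1)=\eta_w(1)=1$. With $Y_i=XA_i(w)-A_i(z)X$, we get $\sum Y_iY_i^*=\eta_z(XX^*)-XX^*$. Pairing with $\ell_z>0$ shows that all $Y_i$ vanish, so the two tuples are similar by Schur's lemma. Hence
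\[
\det(1-P(\Omega^{(n)})/z)=\det(1-P(\Omega^{(n)})/w)\quad\text{for all }n.
\]
Apply Theorem~\ref{thm:algebra}(2) to the top homogeneous part of $P$ and compare top degrees. This gives $z^n=w^n$ for all large $n$, which is impossible.

For the second claim, write $e'A_i=A_ie$ and $e'A(w)-A(z)e=sJ$. Then
\[
(1-\eta_{z,w})(e\rho_w)=e\rho_w-A(z)^{-1}e'A(w)\rho_w=-sz^{-1}J\rho_w.
\]
Write $e\rho_w=X+t\rho_w$ with $\Tr X=0$. The last identity says that $\Lambda_{z,w}(X+(t(z-w)+s)\rho_w)=0$. So $X=0$ and $e=t$. Finally $e'=t$, because the ranges of the $A_i$ span $\CC^m$.
\end{proof}

From now on, $\Gamma$ denotes a compact set of regular points.

\section{Second moments of determinants}\label{sec:moments}

Let $\eta(X)=\sum_iB_iXB_i^*$ be a completely positive map on $M_M$, and put $n=N-M$. Let the $G_i'$ be independent $n\times n$ matrices with independent complex Gaussian entries of variance $1/N$. We set
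\[
L=1-\sum_iB_i\otimes G_i',\qquad Z(\eta)=\EE|\det L|^2,\qquad\eta^+(X)=\eta(X)+N^{-1/2}\Tr(X)1.
\]

\begin{proposition}\label{prop:moments}
\begin{enumerate}
\item Let $Q\in M_M$ have independent complex Gaussian entries of variance $1/N$. Then $Z(\eta)=\EE\det(1+Q^*\eta(Q))^n$.
\item If $\eta$ has spectral radius at most $1-\delta<1$, then
\[
1-\frac{C_M}{N\delta^2}\le Z(\eta)\det(1-\eta)\le1.
\]
\item For every $l\ge0$, we have $\EE\big[|\det L|^2\,\|\wedge^lL^{-1}\|_2^2\big]\le N^{3l/2}Z(\eta^+)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S_l$ act on tensor powers by permuting the factors, and let $\#\sigma$ be the number of cycles of $\sigma$. For a multi-index $I=(i_1,\dots,i_l)$, put $a_I(\sigma)=\Tr(\sigma\,B_{i_1}\otimes\dots\otimes B_{i_l})$. We use
\begin{equation}\label{eq:detexp}
\det(1+Y)=\sum_l\frac1{l!}\sum_{\sigma\in S_l}\sgn(\sigma)\Tr(\sigma Y^{\otimes l}).
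\end{equation}
Expand $\det L$ and its conjugate, and apply Wick's formula. Different degrees are orthogonal. In degree $l$, the $l!$ pairings contribute equally after relabeling. We obtain
\begin{equation}\label{eq:wick}
Z(\eta)=\sum_l\frac1{l!\,N^l}\sum_I\sum_{\sigma,\pi\in S_l}\sgn(\sigma\pi^{-1})\,n^{\#(\sigma\pi^{-1})}\,a_I(\sigma)\overline{a_I(\pi)}.
\end{equation}

For (1), apply \eqref{eq:detexp} to $Y=Q^*\eta(Q)\otimes1_n$, and use $\EE[(Q^*)^{\otimes l}BQ^{\otimes l}]=N^{-l}\sum_\sigma\Tr(\sigma B)\sigma^{-1}$. The result is again \eqref{eq:wick}.

For (2), recall from \cite{Juc74} that the central element $\sum_\sigma\sgn(\sigma)n^{\#\sigma}\sigma$ acts in the irreducible representation of shape $\mu$ as the scalar $\prod_{(i,j)\in\mu}(n+i-j)$. Decompose $a_I=\sum_\mu a_I^\mu$ into isotypic components in $\ell^2(S_l)$. By Schur--Weyl duality, only shapes with at most $M$ rows occur. Thus
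\[
Z(\eta)=\sum_\mu t_\mu\omega_\mu,\qquad t_\mu=\frac1{|\mu|!}\sum_I\|a_I^\mu\|^2\ge0,\qquad\omega_\mu=\prod_{(i,j)\in\mu}\frac{n+i-j}N.
\]
If $\mu_1>n$, then $\omega_\mu=0$. Otherwise all factors lie in $(0,1]$. In both cases $1-|\mu|(|\mu|+M)/N\le\omega_\mu\le1$. Moreover,
\[
\sum_{|\mu|=l}t_\mu=\frac1{l!}\sum_{\sigma\in S_l}\Tr(\sigma\,\eta^{\otimes l}),\qquad\text{so}\qquad\sum_\mu t_\mu s^{|\mu|}=\frac1{\det(1-s\eta)}.
\]
Therefore $t_\mu\det(1-\eta)$ is a probability distribution on shapes. Differentiating twice at $s=1$ shows that $|\mu|$ has second moment at most $C_M\delta^{-2}$. This proves (2).

For (3), note that $\eta^+$ corresponds to $L+\widetilde G$, where $\widetilde G$ is an independent $Mn\times Mn$ matrix with independent complex Gaussian entries of variance $N^{-3/2}$. Distinct minors of $\widetilde G$ are orthogonal. Hence
\[
Z(\eta^+)=\sum_ll!\,N^{-3l/2}\,\EE\big[|\det L|^2\|\wedge^lL^{-1}\|_2^2\big].\qedhere
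\]
\end{proof}

For $z=(z_1,\dots,z_k)$, take $M=km$ and $B_i=\bigoplus_aA_i(z_a)$. We write $Z(z)=Z(\eta)$ and $Z^+(z)=Z(\eta^+)$ for this choice. The map $\eta$ acts on the block $(a,b)$ as $\eta_{z_a,z_b}$, and its spectral radius is $\max_ar(z_a)$.

\begin{corollary}\label{cor:outside}
Let $z_1,\dots,z_k$ lie in a small neighborhood of $\Gamma$, and suppose that $\delta=\min_a(1-r(z_a))\ge CN^{-1/2}$ with $C$ large. Then both $Z(z)$ and $Z^+(z)$ equal
\[
\Big(1+O\Big(\frac1{\sqrt N\delta}\Big)\Big)\prod_{a,b}\sD(z_a,z_b)^{-1}.
\]
\end{corollary}

\begin{proof}
Since $\rho_z$ is uniformly positive definite, $\eta^j(1)\le C(1-\delta)^j$. The perturbation $\eta^+-\eta$ has rank one, so for $0\le s\le1$,
\[
\frac{\det(1-s\eta^+)}{\det(1-s\eta)}=1-sN^{-1/2}\Tr\big((1-s\eta)^{-1}(1)\big)=1+O\Big(\frac1{\sqrt N\delta}\Big).
\]
In particular, $\eta^+$ has spectral radius less than one. Apply Proposition~\ref{prop:moments}(2) to $\eta$ and $\eta^+$, and use $Z\le Z^+$, which is part (3) with $l=0$.
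\end{proof}

\section{Correlation functions near the boundary}\label{sec:corr}

Fix $k\ge1$, and put $M=km$ and $n=N-M$. Transposition preserves the law of the $G_i$, so we may let them act on row vectors from the right. The pencil then acts on $m\times N$ matrices by
\[
L_zv=A(z)v-\sum_iA_ivG_i,
\]
and $f(z)=\det L_z$ is the characteristic polynomial of $P(G)$.

\subsection{Schur frames}

A \emph{Schur frame} consists of orthonormal $m\times N$ matrices $v_1,\dots,v_k$ and a lower triangular $T\in M_k$, with diagonal $z=(z_1,\dots,z_k)$ and strictly lower part $T'$, such that
\begin{equation}\label{eq:frame}
L_{z_a}v_a+\sum_{b<a}T_{ab}Jv_b=0,\qquad1\le a\le k.
\end{equation}
Let $\xi_a$ be the first row of $v_a$. By \eqref{eq:lin}, these equations say that $v_a=(g_j(G)\xi_a)_j$ and $P(G)\xi_a=\sum_{b\le a}T_{ab}\xi_b$. So a Schur frame is a partial Schur decomposition of $P(G)$ for the Hilbert norm $(\sum_j\|g_j(G)\xi\|^2)^{1/2}$. Each ordered $k$-tuple of distinct simple eigenvalues has exactly one frame, up to the phases of the $v_a$. There is a constant $C_0$ such that all frames satisfy $\|T'\|\le C_0$ on the event $\max_i\|G_i\|\le3$.

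Let $R_k(z)$ be the density of the expected number of tuples whose frame has $\|T'\|\le C_0$. Its existence near $\Gamma^k$ is shown below. The omitted tuples have expected number at most $N^ke^{-cN}$. Hence $R_k$ may replace the $k$-point correlation function in all our limits.

Stack the $v_a$ into an $M\times N$ matrix $\bv$, and put
\[
\rho=\bv\bv^*,\quad\mathcal A=1\otimes(1-J)+T\otimes J,\quad\bA_i=\mathcal A^{-1}(1\otimes A_i),\quad\eta_T(X)=\sum_i\bA_iX\bA_i^*.
\]
Then \eqref{eq:frame} reads $\mathcal A\bv=\sum_i(1\otimes A_i)\bv G_i$. The pair $(T',\rho)$ ranges over the compact set
\[
\mathcal X=\{(T',\rho)\colon\|T'\|\le C_0,\ \rho\ge0,\ \Tr\rho_{ab}=\delta_{ab}\},
\]
where the $\rho_{ab}$ are the $m\times m$ blocks of $\rho$. Put $\Xi=\rho-\eta_T(\rho)$. For $w\in\Gamma^k$, put $\rho_w=\bigoplus_a\rho_{w_a}$.

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item There is a neighborhood $\mathcal U$ of $\Gamma$ such that $\sum_{j<M}\eta_T^j(\rho)\ge c$ for all $z\in\mathcal U^k$ and $(T',\rho)\in\mathcal X$.
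\item Let $w\in\Gamma^k$ and $\dot\rho=\rho-\rho_w$. The linear part $\Xi_1$ of $\Xi$ in $(z-w,T',\dot\rho)$ has blocks
\[
(\Xi_1)_{ab}=\Lambda_{w_a,w_b}(\dot\rho_{ab}+T_{ab}\rho_{w_b})\quad(a>b),\qquad(\Xi_1)_{aa}=(1-\eta_{w_a})\dot\rho_{aa}+\omega_a.
\]
Here $\omega_a$ does not depend on $(T',\dot\rho)$, and $\Tr(\ell_{w_a}\omega_a)=-2\Re(\partial r(w_a)(z_a-w_a))$.
\item Uniformly in $w\in\Gamma^k$, $z\in\mathcal U^k$ and $(T',\rho)\in\mathcal X$, both $\|\Xi\|$ and $\|\Xi_1\|$ are at least $c\|(T',\dot\rho)\|-C|z-w|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, it suffices to show that the sum is positive definite when $z\in\Gamma^k$. Its range is the smallest subspace containing $\ran\rho$ and invariant under the $\bA_i$. Suppose that this subspace is proper. Then the quotient by it has a simple quotient, which by Jordan--H\"older is isomorphic to a diagonal block $(A_i(u))_i$ with $u\in\{z_1,\dots,z_k\}$. So there is a nonzero $e=(e_1,\dots,e_k)\colon\CC^M\to\CC^m$ with $e\rho=0$ and $e\bA_i=A_i(u)e$. With $e'=A(u)e\mathcal A^{-1}$, this gives
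\[
e_b'L_{z_b}+\sum_{a>b}T_{ab}e_a'J=L_ue_b,\qquad1\le b\le k.
\]
Lemma~\ref{lem:E} and downward induction on $b$ show that each $e_b=e_b'$ is a scalar. Then $0=\Tr(e\rho e^*)=\sum_b|e_b|^2$, a contradiction.

(2) We have $\mathcal A\,\Xi\,\mathcal A^*=\mathcal A\rho\mathcal A^*-\sum_i(1\otimes A_i)\rho(1\otimes A_i)^*$, and both sides vanish at $(w,0,\rho_w)$. Differentiating gives the blocks. The formula for $\Tr(\ell_{w_a}\omega_a)$ is first-order perturbation theory for the simple eigenvalue $r$.

(3) Let $z=w$. By Lemma~\ref{lem:E} and the simplicity of the eigenvalue $1$, the map $(T',\dot\rho)\mapsto\Xi_1$ is injective. We claim that $\Xi$ vanishes only at $(0,\rho_w)$. Suppose that $\Xi=0$, and that $T'$ and $\dot\rho$ vanish in the first $a-1$ block rows and columns. For $b<a$, the block $(a,b)$ of the identity in (2) then gives exactly $\Lambda_{w_a,w_b}(\rho_{ab}+T_{ab}\rho_{w_b})=0$. Thus $\rho_{ab}=0$ and $T_{ab}=0$. The block $(a,a)$ now gives $\rho_{aa}=\rho_{w_a}$. This proves the claim by induction. The bounds follow by compactness and Lipschitz continuity in $z$.
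\end{proof}

\subsection{A Kac--Rice formula}

For $\rho>0$, put
\[
Y=\eta_T(\rho)^{-1}\rho,\qquad\Phi=\Tr Y-\log\det Y-M.
\]
The eigenvalues $y$ of $Y$ are positive, and $\Phi=\sum(y-\log y-1)\ge0$. In particular, $\eta_T(\rho)\le e^{\Phi+1}\rho$, so Lemma~\ref{lem:frames}(1) gives $\rho\ge ce^{-M\Phi}$. Since $\rho$ and $\Xi$ are bounded, we conclude that
\begin{equation}\label{eq:Phi}
(\det\rho)^{-1}\le Ce^{C\Phi},\qquad\Tr Y\le C(1+\Phi),\qquad\Phi\ge c\|\Xi\|^2.
\end{equation}
For fixed $(T,\bv)$, define
\[
F(u)=\frac{f(u)}{\prod_b(u-z_b)},\qquad\mathcal W=\prod_a|z_a|^{-2N}\;\EE\Big[\prod_a|F(z_a)|^2\,\Big|\,\eqref{eq:frame}\Big],
\]
where we condition the Gaussian matrices on the linear equations \eqref{eq:frame}. By unitary invariance, $\mathcal W$ depends only on $(T,\rho)$. On Hermitian matrices we use Lebesgue measure in the diagonal entries and in the real and imaginary parts of the entries below the diagonal.

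\begin{proposition}\label{prop:KR}
For large $N$, all eigenvalues in $\mathcal U$ are almost surely simple. For $z\in\mathcal U^k$,
\[
R_k(z)=\frac{C_N}{\pi^k}\prod_{a<b}|z_a-z_b|^2\int_{\|T'\|\le C_0}\int_{\rho>0}\frac{e^{-N\Phi}}{(\det\rho)^M}\,\mathcal W\;\delta\big((\Tr\rho_{ab})_{a,b}-1\big)\dd\rho\dd T',
\]
where $C_N=N^{MN}e^{-MN}\pi^{-M(M-1)/2}/\prod_{j=1}^{M}(N-j)!$.
\end{proposition}

\begin{proof}
We first exclude singular $\rho$. Suppose that $\rho$ has rank $s<M$ and that \eqref{eq:frame} has a solution $G$. Then $\ran\rho\subseteq\ran\eta_T(\rho)$. Equality would make $\ran\rho$ invariant, contradicting Lemma~\ref{lem:frames}(1). So \eqref{eq:frame} imposes at least $(s+1)N$ independent complex linear conditions on $G$. The pairs $(T,\bv)$ of rank $s$ depend on only $2sN+O(1)$ real parameters. Hence, for large $N$, almost surely all frames with $z\in\mathcal U^k$ and $\|T'\|\le C_0$ have $\rho>0$.

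For $\rho>0$, the matrix $\Psi=\mathcal A\bv-\sum_i(1\otimes A_i)\bv G_i$ is a nondegenerate Gaussian. Its columns are independent, with covariance $\mathcal A\eta_T(\rho)\mathcal A^*/N$. Its density at $0$ is therefore
\begin{equation}\label{eq:density}
(N/\pi)^{MN}\prod_a|z_a|^{-2N}(\det\eta_T(\rho))^{-N}e^{-N\Tr Y}.
\end{equation}
We count the zeros of $\Psi$ in $(T,\bv)$, modulo phases, by the Kac--Rice formula \cite[Chapter 6]{AW09}. We use Lebesgue measure for $T$ and the Fubini--Study measure for $v_a$ on the projective space of $\{v_1,\dots,v_{a-1}\}^\perp$. The resulting measure on frames is $\pi^{-k}\delta((\Tr\rho_{ab})-1)\dd\bv$.

Let $L_u^{(a)}$ equal $J$ on the span of $v_1,\dots,v_a$ and $L_u$ on its orthogonal complement. By \eqref{eq:frame},
\begin{equation}\label{eq:deflate}
f(u)=\prod_{b\le a}(u-z_b)\,\det L_u^{(a)}.
\end{equation}
The $a$th equation in \eqref{eq:frame} involves only $v_1,\dots,v_a$ and the $a$th row of $T$. So the differential of $\Psi$ is block triangular. Its $a$th diagonal block sends $(\dot T_{a1},\dots,\dot T_{aa},\dot v_a)$, with $\dot v_a\perp v_1,\dots,v_a$, to $L^{(a)}_{z_a}(\sum_{b\le a}\dot T_{ab}v_b+\dot v_a)$. By \eqref{eq:deflate}, the real Jacobian is
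\[
\prod_a|\det L_{z_a}^{(a)}|^2=\prod_{a<b}|z_a-z_b|^2\prod_a|F(z_a)|^2.
\]
By Sard's theorem, almost surely all zeros are nondegenerate. For $k=1$ this says that the eigenvalues in $\mathcal U$ are simple. Finally, the image of $\dd\bv$ under $\bv\mapsto\bv\bv^*$ is
\[
\frac{\pi^{MN}(\det\rho)^{N-M}}{\pi^{M(M-1)/2}\prod_{j=1}^M(N-j)!}\dd\rho.
\]
Multiplying by \eqref{eq:density} and the conditional mean of the Jacobian gives the formula.
\end{proof}

The next lemma shows that, near the boundary, removing a Schur frame leaves essentially the same model in dimension $n$.

\begin{lemma}\label{lem:W}
We have $\mathcal W\le C(1+\Phi)^CZ^+(z)$ for $z\in\mathcal U^k$ and $(T',\rho)\in\mathcal X$ with $\rho>0$. If $w\in\Gamma^k$ and $(z-w,T',\rho-\rho_w)\to0$ as $N\to\infty$, then, uniformly in $w$,
\[
\mathcal W=\prod_{a,b}|\sE(w_a,w_b)|^2\,Z(z)+o(Z^+(z)).
\]
\end{lemma}

\begin{proof}
We may take $\bv=(q,0)$ with $q=\rho^{1/2}$. Write
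\[
G_i=\begin{pmatrix}x_i&y_i\\y_i'&G_i'\end{pmatrix},\qquad x_i\in M_M.
\]
The conditions are $\sum\bA_iqx_i=q$ and $\sum\bA_iqy_i=0$. So $x,y,y',G'$ remain independent, and $y'$ and $G'$ keep their laws. The variables $y$ and $x-\bar x$ are orthogonal projections of complex Gaussian vectors with entries of variance $1/N$, where
\[
\bar x_i=q\bA_i^*\eta_T(\rho)^{-1}q,\qquad\sum_i\|\bar x_i\|_2^2=\Tr Y.
\]
Split $m\times N$ matrices into their first $M$ and last $n$ columns. By \eqref{eq:deflate},
\[
F(u)=\det L_u^{(k)}=\det\begin{pmatrix}K_u&-\mathsf b\\-\mathsf c&L_u'\end{pmatrix},\qquad\mathsf cp=\sum_iA_ipy_i,\quad\mathsf bv'=\sum_iA_iv'y_i'.
\]
Here $L_u'$ is the pencil evaluated at $G'$. The map $K_u$ equals $J$ on the span of the block rows of $q$, and equals $p\mapsto A(u)p-\sum A_ipx_i$ on the orthogonal complement. It has bounded size and is continuous in $(u,\rho,x)$.

Take direct sums over $u=z_1,\dots,z_k$, and keep the letters $K,\mathsf b,\mathsf c,L'$ for them. Then
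\[
\prod_aF(z_a)=\det L'\,\det(K-\mathsf bL'^{-1}\mathsf c).
\]
The last determinant is $\det K$ plus a finite sum of terms. Each is a minor of $K$ times a minor of $\mathsf bL'^{-1}\mathsf c$ of some order $l\ge1$. The latter is obtained by pairing $\wedge^lL'^{-1}$ with a wedge of $l$ rows of $\mathsf b$ and a wedge of $l$ columns of $\mathsf c$. These wedges are independent. Each is a bounded linear image of $\gamma^{\otimes l}$ for a complex Gaussian vector $\gamma$ with entries of variance $1/N$, so its covariance is at most $CN^{-l}$. Thus the mean square of the minor, given $G'$, is at most $CN^{-2l}\|\wedge^lL'^{-1}\|_2^2$. Proposition~\ref{prop:moments}(3) and \eqref{eq:Phi} now yield
\[
\EE\Big|\prod_aF(z_a)-\det K\det L'\Big|^2\le C(1+\Phi)^CN^{-1/2}\prod_a|z_a|^{2n}Z^+(z).
\]
Also $\EE|\det L'|^2=\prod_a|z_a|^{2n}Z(z)$, and $K$ is independent of $L'$. This proves the first claim.

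For the second claim, it remains to evaluate $\det K_u$ at $(z,T',\rho,x)=(w,0,\rho_w,\bar x)$. There $\bar x_i=q\bA_i^*q^{-1}$. The substitution $p=eq^{-1}$ conjugates the map $p\mapsto A(u)p-\sum A_ip\bar x_i$ to $\bigoplus_bA(u)(1-\eta_{u,w_b})$, whose determinant is $u^M\prod_b\sD(u,w_b)$. As in \eqref{eq:deflate}, this determinant also equals $\prod_b(u-w_b)\det K_u$. Hence $\det K_u=u^M\prod_b\sE(u,w_b)$.
\end{proof}

\subsection{Asymptotics}

\begin{theorem}\label{thm:corr}
Let $w\in\Gamma^k$ and $|z_a-w_a|\le N^{-2/5}$. Write $\kappa_a,\beta_a,\theta_a$ for the values at $w_a$, and put $\zeta_a=\sqrt{\pi\theta_aN}\,(z_a-w_a)/\sn(w_a)$. Then, uniformly,
\begin{equation}\label{eq:main}
R_k(z)=\prod_a\Big(\kappa_a\theta_a\sqrt{\frac{N\beta_a}{2\pi}}\,e^{-2(\Re\zeta_a)^2}\Big)\prod_{a<b}|z_a-z_b|^2|\sE(w_a,w_b)|^2\,\big(Z(z)+o(Z^+(z))\big).
\end{equation}
Moreover, for all $z$ in a fixed neighborhood of $\Gamma$,
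\begin{equation}\label{eq:crude}
R_1(z)\le N^Ce^{-cN(1-r(z))^2}Z^+(z).
\end{equation}
\end{theorem}

\begin{proof}
Stirling's formula gives $C_N\sim(N/2\pi)^{M/2}(N/\pi)^{M(M-1)/2}$. This is the normalizing constant of the Gaussian Hermitian matrix $H\in M_M$ with density proportional to $e^{-N\Tr H^2/2}$.

By \eqref{eq:Phi} and Lemma~\ref{lem:W}, the integrand in Proposition~\ref{prop:KR} is at most $Ce^{-(N-C)\Phi}Z^+(z)$. For $k=1$, we have $\Tr(\ell_z\Xi)=(1-r(z))\Tr(\ell_z\rho)$, so $\Phi\ge c(1-r(z))^2$. This proves \eqref{eq:crude}.

On the region $\|(T',\dot\rho)\|>N^{-3/8}$, Lemma~\ref{lem:frames}(3) gives $N\Phi\ge cN^{1/4}$. Since $|\zeta_a|^2\le CN^{1/5}$, this region contributes only to the error in \eqref{eq:main}. On the remaining region,
\[
\Phi=\tfrac12\|\rho_w^{-1/2}\Xi_1\rho_w^{-1/2}\|_2^2+O(N^{-9/8}).
\]
Therefore $C_N(\det\rho)^{-M}e^{-N\Phi}=(1+o(1))\,p(\Xi_1)$, where $p$ is the density of $\rho_w^{1/2}H\rho_w^{1/2}$. We replace $\mathcal W$ by its value from Lemma~\ref{lem:W}. We then extend the integral of $p(\Xi_1)$ to all $(T',\dot\rho)$, which is allowed by Lemma~\ref{lem:frames}(3).

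The blocks $(a,b)$ with $a\ge b$ of $\rho_w^{1/2}H\rho_w^{1/2}$ are independent, so the integral factorizes. For $a>b$, the change of variables in Lemma~\ref{lem:frames}(2) gives the factor $|\sE(w_a,w_b)|^{-2}$.

For $a=b$, the map $X+t\rho_{w_a}\mapsto(1-\eta_{w_a})X+t\rho_{w_a}$, where $\Tr X=0$, has determinant $\kappa_a$. It carries the coordinate $\Tr(\cdot)$ to the coordinate $\Tr(\ell_{w_a}\cdot)$. So the factor is $\kappa_a^{-1}$ times the density of $\Tr(\ell_{w_a}\rho_{w_a}^{1/2}H_{aa}\rho_{w_a}^{1/2})$ at the point $\Tr(\ell_{w_a}\omega_a)=2\sqrt{\beta_a/N}\,\Re\zeta_a$. This variable is centered Gaussian with variance $\beta_a/N$. The factor is thus
\[
\kappa_a^{-1}\sqrt{N/(2\pi\beta_a)}\;e^{-2(\Re\zeta_a)^2}.
\]
By \eqref{eq:theta} and \eqref{eq:DE}, we have $|\sE(w_a,w_b)|=|\sE(w_b,w_a)|$ and $|\sE(w_a,w_a)|^2=\pi\kappa_a^2\theta_a\beta_a$. Multiplying the factors gives \eqref{eq:main}.
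\end{proof}

\section{Edge universality}\label{sec:edge}

The Ginibre edge process is the determinantal process on $\CC$ with kernel
\[
K_{\mathrm{edge}}(\zeta,\omega)=\frac1{2\pi}\exp\Big(\zeta\bar\omega-\frac{|\zeta|^2+|\omega|^2}2\Big)\erfc\Big(\frac{\zeta+\bar\omega}{\sqrt2}\Big).
\]
For one Ginibre matrix, the correlation functions of the points $\sqrt N(\lambda_j-1)$ converge locally uniformly to those of this process \cite{FH99,BS09}.

\begin{lemma}\label{lem:micro}
Fix a regular point $w$, and let $z_a=w+\sn(w)\zeta_a/\sqrt{\pi\theta(w)N}$. Uniformly for bounded $\zeta_1,\dots,\zeta_k$, we have $Z^+(z)=O(N^{k^2/2})$ and
\[
\kappa(w)^{k^2}\Big(\frac{\beta(w)}N\Big)^{k^2/2}Z(z)\to\mathcal I_k(\zeta):=\frac1{\pi^{k^2}}\int_{M_k}\exp\Big(-\sum_{a,b}(\zeta_a+\bar\zeta_b)|q_{ab}|^2-\frac12\Tr\big((q^*q)^2\big)\Big)\dd q.
\]
\end{lemma}

\begin{proof}
Conjugating all $A_i(\cdot)$ by a fixed $g\in\mathrm{GL}_m$ does not change $Z$. It replaces $\rho_w$ by $g\rho_wg^*$ and $\ell_w$ by $(g^*)^{-1}\ell_wg^{-1}$. Choose $g$ so that these become the same matrix $\varsigma>0$. Then $\Tr\varsigma^2=1$ and $\Tr\varsigma^4=\beta$.

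The positive map $\eta_w^*\eta_w$ fixes $\varsigma>0$, so it has spectral radius one. Thus $\eta_w$ is a contraction for $\|\cdot\|_2$. Its fixed points are the multiples of $\varsigma$, and it preserves $\varsigma^\perp$. Hence $\Re\langle X,(1-\eta_w)X\rangle\ge c\|X\|_2^2$ for $X\perp\varsigma$.

We apply Proposition~\ref{prop:moments}(1). Both maps $\eta$ and $\eta^+$ equal $\mathrm{id}_{M_k}\otimes\eta_w+O(N^{-1/2})$, and the following two bounds hold for either one. Write $Q=Q_0+Q_1$ with $Q_0\in M_k\otimes\varsigma$ and $Q_1\perp M_k\otimes\varsigma$. For $\|Q\|_2\le\epsilon$ with $\epsilon$ small, Taylor expansion gives
\[
\log|\det(1+Q^*\eta(Q))|-\|Q\|_2^2\le-c\|Q_1\|_2^2-c\|Q_0\|_2^4+CN^{-1/2}\|Q\|_2^2.
\]
For $\|Q\|_2\ge\epsilon$, the inequality $|\det(1+Q^*X)|^2\le\det(1+Q^*Q)\det(1+X^*X)$ gives
\[
\log|\det(1+Q^*\eta(Q))|\le(1-c)\|Q\|_2^2.
\]
So the second region contributes $O(e^{-cN})$.

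In the first region, put $Q_0=(\beta N)^{-1/4}q\otimes\varsigma$ and $Q_1=N^{-1/2}Q'$. The Gaussian normalization times the Jacobian is $\pi^{-M^2}(N/\beta)^{k^2/2}$. The first bound dominates the integrand by $C\exp(-c\|Q'\|_2^2-c\|q\|_2^4)$. This proves the estimate for $Z^+$.

For $Z$, first-order perturbation theory gives
\[
\langle\varsigma,\eta_{z_a,z_b}(\varsigma)\rangle=1-\sqrt{\beta/N}\,(\zeta_a+\bar\zeta_b)+O(1/N).
\]
So the exponent $n\log\det(1+Q^*\eta(Q))-N\|Q\|_2^2$ converges to
\[
-\sum_{a,b}(\zeta_a+\bar\zeta_b)|q_{ab}|^2-\tfrac12\Tr\big((q^*q)^2\big)-\langle Q',(1-\mathrm{id}\otimes\eta_w)Q'\rangle.
\]
The integral over $Q'$ is $\pi^{M^2-k^2}\kappa^{-k^2}$, and dominated convergence finishes the proof.
\end{proof}

\begin{theorem}\label{thm:edge}
Let $w$ be a regular point of $\partial\Sigma$. Then the point process formed by
\[
\sqrt{\pi\theta(w)N}\;\frac{\lambda_j-w}{\sn(w)},\qquad1\le j\le N,
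\]
converges in distribution to the Ginibre edge process. All its correlation functions converge in $L^1_{\mathrm{loc}}$.
\end{theorem}

\begin{proof}
Insert Lemma~\ref{lem:micro} into \eqref{eq:main} with all $w_a=w$. The powers of $\kappa$ and $\beta$ cancel, and locally uniformly
\[
\frac{R_k(z)}{(\pi\theta(w)N)^k}\to\frac1{\pi^k(2\pi)^{k/2}}\prod_{a<b}|\zeta_a-\zeta_b|^2\prod_ae^{-2(\Re\zeta_a)^2}\,\mathcal I_k(\zeta).
\]
The limit does not depend on $P$ or $w$. For $P=x_1$ and $w=1$ we have $r(z)=|z|^{-2}$, $\theta=1/\pi$ and $\sn=1$, so the limit is $\det(K_{\mathrm{edge}}(\zeta_a,\zeta_b))_{a,b}$. A determinantal process with a locally bounded Hermitian kernel is determined by its correlation functions. Convergence in distribution follows by the method of moments.
\end{proof}

The limiting intensity tends to $1/\pi$ as $\Re\zeta\to-\infty$. Thus $N\theta(w)$ is the density of eigenvalues just inside the boundary.

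\section{Extreme eigenvalues}\label{sec:extreme}

\subsection{Poisson statistics}

For small $t_0>0$, use coordinates $z=w+t\,\sn(w)$ on the outer collar $\{w\in\Gamma,\ 0<t\le t_0\}$. With $\dd s$ denoting arc length in $w$, define a measure on the collar by
\[
\dd I_N=\frac{\sqrt{N\theta(w)/2}}{2\pi t}\,e^{-2\pi\theta(w)Nt^2}\dd s\dd t.
\]

\begin{theorem}\label{thm:poisson}
Let $\sqrt N\,t_N\to\infty$. Let $S_N^1,\dots,S_N^l$ be disjoint Borel subsets of the collar, contained in $\{t\ge t_N\}$, such that $I_N(S_N^i)\to\Lambda_i<\infty$. Then the numbers of eigenvalues in these sets converge jointly to independent Poisson variables with means $\Lambda_1,\dots,\Lambda_l$.
\end{theorem}

\begin{proof}
By \eqref{eq:crude} and Corollary~\ref{cor:outside}, the part of the collar with $t>N^{-2/5}$ contains no eigenvalue with probability tending to one. Its $I_N$-measure also tends to zero, so we remove it.

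On the rest, $\Re\zeta_a=\sqrt{\pi\theta_aN}\,t_a$ and $\sD(z_a,z_a)=2\kappa_a\sqrt{\pi\theta_a\beta_a}\,t_a(1+o(1))$. Theorem~\ref{thm:corr} and Corollary~\ref{cor:outside} give, uniformly,
\begin{equation}\label{eq:factor}
R_k(z)\dd z=(1+o(1))\prod_{a<b}\chi_{ab}^2\prod_a\dd I_N(z_a),\qquad\chi_{ab}=\frac{|z_a-z_b|\,|\sE(w_a,w_b)|}{|\sD(z_a,z_b)|}.
\end{equation}
By \eqref{eq:DE},
\[
\sD(z_a,z_b)=(z_a-z_b)\sE(w_a,w_b)+O(t_a+t_b),
\]
and $|\sE|\ge c$ on $\Gamma^2$ by Lemma~\ref{lem:E}. Hence $\chi_{ab}=1+O(1/B)$ if $|z_a-z_b|\ge B(t_a+t_b)$ with $B$ large. For the other pairs, Taylor expansion gives
\[
\Re\sD(z_a,z_b)=\tfrac12\big(\sD(z_a,z_a)+\sD(z_b,z_b)\big)+O(|z_a-z_b|^2)\ge c(t_a+t_b).
\]
Thus $\chi_{ab}$ is bounded in all cases.

Close pairs have negligible mass. Indeed, for fixed $B$ and uniformly in $z_a$,
\[
I_N\{z_b\colon t_b\ge t_N,\ |z_b-z_a|\le2Bt_b\}\le CB\int_{t_N}^\infty\sqrt N\,e^{-cNt^2}\dd t\to0,
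\]
and the total mass of the sets $S_N^i$ is bounded. Let $N\to\infty$ and then $B\to\infty$ in \eqref{eq:factor}. All mixed factorial moments of the counts converge to $\prod_i\Lambda_i^{k_i}$, which proves the theorem.
\end{proof}

Together with Lemma~\ref{lem:regular}(2), Theorems~\ref{thm:edge} and~\ref{thm:poisson} prove Theorem~\ref{thm:C}.

\subsection{The Gumbel law}\label{sec:gumbel}

We now allow $P(0)\ne0$, and translate all previous objects accordingly.

\begin{theorem}\label{thm:gumbel}
Under the hypothesis of Theorem~\ref{thm:A}, the set $\mathcal M=\{z\in\Sigma\colon h(z)=h_*\}$ consists of regular points. The conclusion of Theorem~\ref{thm:A} holds, with constants given by one of the following cases.
\begin{enumerate}
\item $\mathcal M$ is finite. At each of its points, $h_*-h$ vanishes along $\partial\Sigma$ to an even order $j$. Among the points that maximize $(1-1/j)/\theta$, take one with the largest $j$. Then $\theta_*$ is the value of $\theta$ there, $\alpha=\frac12-\frac1{2j}$ and $\nu=1+\frac1{2j}$.
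\item $h(z)=|z|$ and $\mathcal M$ is a circle. Then $\theta_*=\min_{\mathcal M}\theta$, $\alpha=\frac12$ and $\nu=1+\frac1j$. Here $j$ is the largest order of vanishing of $\theta-\theta_*$ on $\mathcal M$, with $j=\infty$ if $\theta$ is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
Each point of $\mathcal M$ lies on the boundary of a disc contained in $\{h>h_*\}$, so it is regular by Lemma~\ref{lem:regular}(1). Let $\Gamma$ be a small compact neighborhood of $\mathcal M$ in $\partial\Sigma$. The function $g=h_*-h$ is nonnegative and real analytic along $\Gamma$.

If $\mathcal M$ is infinite, it contains an arc of the level set $\{h=h_*\}$. That level set avoids the interior point $P(0)$ of $\Sigma$, so $\sD(z,z)$ is real analytic along it and vanishes identically. Thus $r\ge1$ on the whole level set. This is impossible for a line, and for a circle it gives case (2).

By strong convergence \cite{HT05}, for each $\epsilon>0$ all eigenvalues lie within distance $\epsilon$ of $\Sigma$ with probability tending to one. So we may assume that all eigenvalues with $h>h_*$ lie in the collar over $\Gamma$. For $u\asymp\sqrt{\log N}$, let $S_N$ be the part of the collar where $h>h_*+u/\sqrt N$. Since $h$ is $1$-Lipschitz, $t\ge u/\sqrt N$ on $S_N$. By Theorem~\ref{thm:poisson}, it suffices to show that $I_N(S_N)\to e^{-x}$ when $2\pi\theta_*u^2=\gamma_N+x$.

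We have $|\nabla h|=1$, and $g'^2\le Cg$ because $g\ge0$. Hence
\[
h(w+t\,\sn(w))=h_*-g(w)+t\big(1+O(g(w)+t)\big).
\]
The region $t>N^{-2/5}$ is negligible, and elsewhere $Nt^3\to0$. Integrating in $t$ therefore gives
\begin{equation}\label{eq:mean}
I_N(S_N)=(1+o(1))\int_\Gamma\frac{\sqrt N\,\exp\big(-2\pi\theta\,(u+\sqrt Ng)^2\big)}{8\pi^2\sqrt{2\theta}\,(u+\sqrt Ng)^2}\dd s+o(1).
\end{equation}

In case (1), suppose $g\sim a|s|^j$ at a point of $\mathcal M$. Only $|s|\le N^{-1/(4j)}$ matters, and there $\theta$ may be replaced by its value at the point. The contribution to \eqref{eq:mean} is asymptotic to
\[
\frac{\sqrt N\,e^{-2\pi\theta u^2}}{8\pi^2\sqrt{2\theta}\,u^2}\,\big(4\pi\theta a\sqrt N\,u\big)^{-1/j}\int_\RR e^{-|s|^j}\dd s.
\]
This is a constant times $N^{\alpha_j}(u^2)^{-\nu_j}e^{-2\pi\theta u^2}$, with $\alpha_j=\frac12-\frac1{2j}$ and $\nu_j=1+\frac1{2j}$.

Insert $2\pi\theta_*u^2=\alpha\log N-\nu\log\log N+C_*+x$. A point with $\alpha_j/\theta<\alpha/\theta_*$ contributes a negative power of $N$. A point with equality and a smaller $j$ contributes a negative power of $\log N$, because $\alpha_j/\nu_j=(j-1)/(2j+1)$ increases with $j$. The remaining points have the same $j$ and $\theta=\theta_*$. Their total contribution converges to a positive constant times $e^{-C_*-x}$, and we choose $C_*$ to make this $e^{-x}$.

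In case (2), $g=0$ and $\theta$ is real analytic on the circle. Laplace's method shows that the integral in \eqref{eq:mean} is asymptotic to a positive constant times $N^{1/2}(u^2)^{-1-1/j}e^{-2\pi\theta_*u^2}$. We choose $C_*$ in the same way.
\end{proof}

For $P=x_1$, formula \eqref{eq:mean} recovers the centerings of \cite{Rid03} and \cite{CESX22}, including their constant terms.

\subsection{Homogeneous polynomials and examples}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $p=\deg P$. Words in the $c_i$ are orthonormal in $L^2(\tau)$, and we choose $g_1,\dots,g_m$ homogeneous and orthonormal. Then \eqref{eq:lin} gives $\sum_iA_iA_i^*=1$. The $A_i$ permute the $p$ graded pieces cyclically, so the tuple $(A_i(z))$ is similar to $(z^{-1/p}A_i)$. Hence $r(z)=|z|^{-2/p}$, the set $\Sigma$ is the closed unit disc, and $\theta$ is constant on the unit circle. The irreducibility hypothesis holds by Theorem~\ref{thm:algebra}(4).

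We compute $\theta$ at $w=1$, where $\rho_1=1/m$. Let $P_j$ be the coefficient array of $P$, viewed as a $d^j\times d^{p-j}$ matrix. For $1\le j\le p$, the first row of $A_{i_1}\cdots A_{i_j}$ is the coordinate vector of $\mathsf s_{i_j}\cdots\mathsf s_{i_1}P$. So $\eta_1^{*j}(J)$ has the same nonzero eigenvalues as $P_jP_j^*$, and $\eta_1^{*p}(J)=J$. For $0\le j<p$, these matrices have trace one and live on different graded pieces. Therefore
\[
\ell_1\rho_1=\frac1p\sum_{j=0}^{p-1}\eta_1^{*j}(J),\qquad\beta(1)=\frac1{p^2}\sum_{j=0}^{p-1}\Tr\big((P_jP_j^*)^2\big).
\]
The $p+1$ noncrossing pairings that contribute to $\tau(|P(c)|^4)$ give $\sum_{j=0}^p\Tr((P_jP_j^*)^2)$, and the last term is $1$. Thus $p^2\beta=\sigma^2$. Since $|\partial r|=1/p$ on the circle, $\theta=1/(\pi\sigma^2)$.

With $y=2u^2/\sigma^2$, the integral in \eqref{eq:mean} equals $\sqrt{N/(2\pi\sigma^2)}\;e^{-y}/(2y)$. It tends to $e^{-x}$ when $2y=\log(N/(2\pi\sigma^2))-2\log\log N+2x$.
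\end{proof}

\begin{example}
For the normalized commutator or anticommutator $P=(x_1x_2\pm x_2x_1)/\sqrt2$, we have $P_1P_1^*=\frac12\cdot1$, so $\sigma^2=3/2$. In general $\sigma^2=1+\kappa_4$, where $\kappa_4$ is the second term of the determining sequence of the $R$-diagonal element $P(c)$. By Theorem~\ref{thm:B}, the spectral radius fluctuates like that of one Ginibre matrix of size $N/\sigma^2$.
\end{example}

\begin{example}
Let $P=x_1x_2+x_1+x_2$. In the basis $(1,x_2)$,
\[
A_1=\begin{pmatrix}1&1\\0&0\end{pmatrix},\qquad A_2=\begin{pmatrix}1&0\\1&0\end{pmatrix}.
\]
The map $\eta_z$ has a nonzero fixed point exactly when $|z|^2=3+2\Re(1/z)$. The only point of maximal modulus on this curve is $w=2$. There the contact with the circle is quadratic, $P-2$ is irreducible, and
\[
\rho_2=\frac14\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad\ell_2=\frac13\begin{pmatrix}4&1\\1&1\end{pmatrix},\qquad\beta=\frac78,\qquad\partial r=-\frac38.
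\]
So $\theta_*=9/(56\pi)$. Theorem~\ref{thm:gumbel} gives
\[
\PP\Big(\max_j|\lambda_j|\le2+\sqrt{\frac{28(\gamma_N+x)}{9N}}\Big)\to e^{-e^{-x}},\qquad\gamma_N=\tfrac14\log N-\tfrac54\log\log N+C_*.
\]
\end{example}

\end{document}
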